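\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\renewcommand\theenumi{\roman{enumi}}
\newcommand\C{\mathbf C}
\newcommand\R{\mathbf R}
\newcommand\fa{\mathfrak a}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\ft{\mathfrak t}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cQ{\mathcal Q}
\newcommand\cW{\mathcal W}
\newcommand\GL{\mathrm{GL}}
\newcommand\SU{\mathrm{SU}}
\newcommand\quot{/\!\!/}
\newcommand\inner[1]{\langle#1\rangle}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\relint{relint}
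\DeclareMathOperator\ad{ad}
\DeclareMathOperator\re{Re}

\begin{document}

\title{Group-valued Implosion and Conformal Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurtubise, Jeffrey and Sjamaar used group-valued implosion to build a master moduli space of flat $K$-connections on a surface with boundary, and identified it with a complex variety when $K$ is a special unitary group. We treat every simply connected compact group $K$, in every genus and with any positive number of boundary circles. The master moduli space is equivariantly homeomorphic to a normal projective variety, namely $\Proj$ of the algebra of conformal blocks. Its strata are smooth subvarieties, and their symplectic forms are K\"ahler. We also show that the algebra of conformal blocks of a stable pointed curve is finitely generated for every simple Lie algebra, which was known for the classical types.
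\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Flat unitary connections on a punctured Riemann surface, with holonomies in prescribed conjugacy classes, form a compact symplectic space. By the theorem of Mehta and Seshadri \cite{MS} this space is also a projective variety, whose points are parabolic bundles. The theorem extends to every simply connected compact group $K$ \cite{Tel,TW,BS}, provided that parahoric bundles are admitted when a class lies on the wall of the alcove opposite the origin.

Hurtubise, Jeffrey and Sjamaar \cite[\S6]{HJS1} allowed the conjugacy classes to vary. For a surface with $n$ boundary circles they obtained, by implosion, a compact \emph{master moduli space} $M$. It is partitioned into symplectic manifolds and carries an action of $T^n$, where $T$ is a maximal torus of $K$. Its symplectic quotients are the moduli spaces with fixed classes. They predicted that $M$ is a complex variety. For $\SU(2)$ this is due to Hurtubise and Jeffrey \cite{HJ}, and for $\SU(r)$ it is the subject of \cite{HJS2}, where $M$ is identified with a moduli space of framed parabolic sheaves. That construction, like its later use in \cite{BH}, depends on vector bundles. To our knowledge the problem has remained open for general $K$.

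In this paper we solve it, with no restriction on $K$, on the genus, or on $n\ge1$. Let $C$ be the curve obtained by capping off the surface, and let $R$ be the algebra of conformal blocks of $C$ with its $n$ marked points, summed over all levels and weights. We prove that $X=\Proj R$ is a normal projective variety (Theorem \ref{t:fg}), and we write down a $T^n$-equivariant homeomorphism $F\colon M\to X$ which takes symplectic quotients to GIT quotients (Theorem \ref{t:main}). Moreover, $F$ maps every stratum of $M$ diffeomorphically onto a smooth subvariety of $X$, on which the symplectic form is K\"ahler (Theorem \ref{t:kahler}).

Finite generation of $R$ has a history of its own. For stable curves it was proved for $\mathfrak{sl}_r$ by Belkale and Gibney \cite{BG} without marked points and by Moon and Yoo \cite{MY} in general, and both papers ask about other Lie algebras. Wilson \cite{Wil} treated types A and C without marked points, and Zhang and Zhou \cite{ZZ} recently treated all classical types. Corollary \ref{c:stable} answers the question for all types.

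We take from the literature the Mehta--Seshadri theorem for a single rational weight. The finite generation argument is a form of variation of GIT, in the spirit of Hu and Keel \cite{HK}. The formula for $F$ combines the usual extension of a flat bundle across the punctures with a rescaling modelled on \cite[\S6]{GJS} and on Guillemin's toric potential \cite{Gui}. The main new point is an inequality comparing two flat connections with \emph{different} holonomy classes on the same holomorphic bundle (Lemma \ref{l:monotone}). It refines the subharmonicity argument for the uniqueness of flat metrics, as found in Donaldson's work \cite{Don}.

Section \ref{s:flat} sets up the symplectic and the holomorphic objects. In Section \ref{s:algebra} we construct $X$. Section \ref{s:lemmas} contains two lemmas on flat connections, from which we deduce in Section \ref{s:homeo} that $F$ is a homeomorphism. The strata are studied in Section \ref{s:kahler}. Appendix \ref{s:appendix} derives the facts we need about a single rational weight. An index of notation follows it.

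\section{Flat connections and framed bundles}\label{s:flat}

\subsection*{The master moduli space}

The space $M$ is the product of the corresponding spaces for the almost simple factors of $K$, and so are its strata. We therefore assume that $K$ is almost simple. In general one takes for $X$ the product of the varieties attached to the factors.

Let $G=K^\C$, let $B=T^\C N$ be the Borel subgroup of the positive roots, and put $\fa=i\ft$. Let $\inner{\cdot,\cdot}$ be the invariant form on $\fg$ for which long roots have square length $2$. We use it to regard weights as elements of $\fa$. The form $(\cdot,\cdot)=-\inner{\cdot,\cdot}$ is positive on $\fk$. The closed alcove $\bar\cA\subset\fa$ is defined by the nonnegativity of the functions $\inner{\xi,\alpha^\vee}$, for $\alpha$ simple, and $1-\inner{\xi,\alpha_{\max}^\vee}$. Put $\Delta=\bar\cA^n$. The letter $\beta$ will range over these affine functions on the $n$ factors of $\Delta$.

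Faces of $\Delta$ are taken to be relatively open. For a face $\sigma$ let $\fa_\sigma\subset\fa^n$ be the linear space parallel to $\sigma$. Let $K_\sigma\subset K^n$ and $G_\sigma\subset G^n$ be the centralizers of $\exp2\pi i\xi$ for $\xi\in\sigma$, and let $K'_\sigma$ and $G'_\sigma$ be their commutator subgroups. These groups are connected and independent of $\xi$, and the centre of $\fk_\sigma$ is $i\fa_\sigma$ \cite[Appendix A]{HJS1}.

Let $C$ be a compact Riemann surface of genus $g$ with disjoint closed coordinate discs $D_j=\{|z_j|\le1\}$ centred at points $p_1,\dots,p_n$. Let $\Sigma$ be the complement of the open discs and $C^\circ$ the complement of the $p_j$. We write $z=|z|e^{i\theta}$ and drop the index $j$ when possible.

Let $Z$ be the space of isomorphism classes of triples $m=(A,u,\xi)$. Here $A$ is a flat connection on a $K$-bundle over $C^\circ$, $\xi\in\Delta$, and $u_j$ is a frame over $D_j-\{p_j\}$ in which $A=d+i\xi_j\,d\theta$. Put $\Phi(m)=\xi$. The frame $u_j$ is determined by its value $u_j(1)$ at $z_j=1$. So $Z$ is the preimage of $\exp(2\pi i\Delta)$ under the moment map of the quasi-Hamiltonian manifold $M(\Sigma)=K^{2(g+n-1)}$ of \cite[\S9]{AMM}. In particular $Z$ is compact. If $\xi\in\sigma$, then $k\in K_\sigma$ acts on $m$ by $u_j(1)\mapsto u_j(1)k_j$.

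The \emph{master moduli space} $M$ is the quotient of $Z$ obtained by dividing each $\Phi^{-1}(\sigma)$ by $K'_\sigma$. The map $\Phi$ and the $T^n$-action descend to $M$. The \emph{strata} of $M$ are the connected components of the orbit type subsets of the spaces $\Phi^{-1}(\sigma)/K'_\sigma$. Their symplectic forms are induced by
\[
\omega(a,a')=\int_\Sigma(a\wedge a'),
\]
because the two-form of $M(\Sigma)$ differs from this by a boundary term which vanishes on constant $\ft$-valued boundary values \cite[\S\S8--9]{AMM}. Other sign conventions amount to reversing the orientation of $\Sigma$ or to replacing $\bar\cA$ by its Weyl conjugate $-\bar\cA$, and do not affect the results.

\subsection*{Framed bundles}

A \emph{framed bundle} $(E,e)$ is a holomorphic $G$-bundle on $C$ with points $e_j\in E_{p_j}/N$. A local holomorphic section of $E$ representing $e_j$ is an \emph{adapted frame}, and is also denoted by $e_j$. The stack $\cB$ of framed bundles is smooth and irreducible. By the Harder--Narasimhan stratification, it has an open substack of finite type whose complement has codimension at least two. The torus $(T^\C)^n$ acts on the framings.

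Let $L$ be the pullback to $\cB$ of the positive generator of the Picard group of the stack of $G$-bundles. For an integer $\ell$ and a weight $\lambda$ of $T^n$ put
\[
R_{\ell,\lambda}=\{\,s\in H^0(\cB,L^\ell)\mid s(E,et)=\lambda(t)s(E,e)\,\},
\qquad R=\bigoplus_{\ell,\lambda}R_{\ell,\lambda}.
\]
By \cite{LS,Sor}, $R_{\ell,\lambda}$ is a finite-dimensional space of conformal blocks of level $\ell$. It vanishes unless $\ell\ge0$ and $\lambda\in\ell\Delta$, and $R_{0,0}=\C$. The ring $R$ is the \emph{algebra of conformal blocks} \cite{Man}. We grade it by $\ell$ and put $X=\Proj R$.

Each $m\in Z$ defines a framed bundle $b(m)$. The operator $\bar\partial_A$ makes the associated $G$-bundle on $C^\circ$ holomorphic. We extend it over $p_j$ by declaring the holomorphic section
\[
e_j=u_j|z_j|^{\xi_j}
\]
to be an adapted frame. The multivalued frame $e_jz_j^{-\xi_j}$ is parallel. Thus $b(m)$ is a flat bundle glued to trivial bundles on the discs by the functions $z_j^{\xi_j}$. This description makes sense for holonomies in $G$ and complex $\xi$. So $b$ is the restriction to $Z$ of a holomorphic family, and elements of $R$ pull back to continuous sections on $Z$ which are smooth along submanifolds.

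\subsection*{Isomorphisms along a face}

Let $\xi\in\sigma$. A \emph{$\sigma$-isomorphism} from $(E,e)$ to $(E',e')$ is a holomorphic isomorphism $\psi$ over $C^\circ$ such that, if $\psi(e_j)=e'_j\gamma_j$ in adapted frames, the limits
\begin{equation}\label{e:limit}
\gamma_j^0=\lim_{z\to0}z^{\xi_j}\gamma_j(z)z^{-\xi_j}\qquad(0\le\theta\le2\pi)
\end{equation}
exist in $G$. The loops $\gamma$ with this property form the parahoric group of $\sigma$, and $\gamma\mapsto\gamma^0$ is the projection onto its Levi quotient $G_\sigma$. Neither depends on the choice of $\xi\in\sigma$; see \cite[\S2]{BS}. Changes of adapted frame belong to this group and project onto a maximal unipotent subgroup $N_\sigma$ of $G_\sigma$. We call $\psi$ \emph{strict} if $\gamma^0\in G'_\sigma$.

Let $\cQ_\sigma$ be the stack of framed bundles up to $\sigma$-isomorphism, that is, the stack of parahoric bundles of type $\sigma$. Let $\cF_\sigma$ be the stack of framed bundles up to strict $\sigma$-isomorphism. Both are smooth, and there are morphisms
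\[
\cB\longrightarrow\cF_\sigma\longrightarrow\cQ_\sigma.
\]
The first is a bundle with fibre $G'_\sigma/N_\sigma$, and the second is a torsor for the torus $G_\sigma/G'_\sigma$. Acting on $m\in\Phi^{-1}(\sigma)$ by $k\in K_\sigma$ replaces $e$ by $ez^{-\xi}kz^\xi$. So $b(mk)$ is $\sigma$-isomorphic to $b(m)$, and strictly so if $k\in K'_\sigma$.

\section{The algebra of conformal blocks}\label{s:algebra}

\subsection*{Stability polytopes}

Let $(E,e)$ be a framed bundle and $\tau$ a reduction of $E$ to a maximal standard parabolic subgroup, with fundamental weight $\varpi$. Then $\tau$ is a line subbundle $\cL_\tau$ of $E(V_\varpi)$. By the Bruhat decomposition there is an adapted frame at $p_j$ in which $\cL_\tau$ is spanned by a constant extremal vector, of weight $\mu_j$ say. Put
\[
d_\tau(\xi)=\deg\cL_\tau+\sum_j\inner{\mu_j,\xi_j},\qquad
\Pi(E)=\{\,\xi\in\Delta\mid d_\tau(\xi)\le0\text{ for all }\tau\,\}.
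\]
Thus $\Pi(E)$ is the set of weights for which the underlying parabolic bundle is semistable.

In a metric for which $e_j|z|^{-\xi_j}$ is unitary, a local generator of $\cL_\tau$ has norm comparable to $|z|^{\inner{\mu_j,\xi_j}}$. Hence the restriction of $d_\tau$ to $\bar\sigma$ is unchanged by $\sigma$-isomorphisms. The degrees are integers and the $\mu_j$ lie in a finite set, so only finitely many of the possible functions $d_\tau$ vanish anywhere on $\Delta$. Therefore $\Pi(E)$ is a rational polytope, possibly empty, and \emph{only finitely many polytopes occur}.

Call a reduction to a standard parabolic subgroup $P$ \emph{split} if it is induced by a reduction to the Levi subgroup of $P$ which contains $e_jw_j$, for suitable adapted frames $e_j$ and elements $w_j$ normalizing $T$. If $P$ is maximal and $\tau$ is split, the opposite reduction $\tau^-$ has line bundle $\cL_\tau^{-1}$ and weights $-\mu_j$. So
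\begin{equation}\label{e:opposite}
d_{\tau^-}=-d_\tau.
\end{equation}

The next statement is the Mehta--Seshadri theorem for parahoric bundles \cite{Tel,TW,BS}, in the form in which we need it. The references make various assumptions on the genus or the weight, so we derive it in Appendix \ref{s:appendix}.

\begin{proposition}\label{p:rational}
Let $\zeta\in\sigma$ be rational, and let $\cQ(\zeta)\subset\cQ_\sigma$ be the open substack of bundles with $\zeta\in\Pi(E)$. For a suitable $\ell_0>0$ put $R(\zeta)=\bigoplus_{k\ge0}R_{k\ell_0,k\ell_0\zeta}$.
\begin{enumerate}
\item\label{i:sections} $R(\zeta)$ is finitely generated and is the section ring of a line bundle on $\cQ_\sigma$. The common zero set of its elements of positive degree is the complement of $\cQ(\zeta)$.
\item\label{i:good} $\cQ(\zeta)=[U/\GL_d]$ for a smooth variety $U$, and $U\to\Proj R(\zeta)$ is a good quotient.
\item\label{i:flat} Every closed point of $\cQ(\zeta)$ is represented by some $b(m)$ with $\Phi(m)=\zeta$.
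\item\label{i:jh} Every $E$ in $\cQ(\zeta)$ has a reduction $\tau$ to a standard parabolic subgroup $P$, possibly $G$, with two properties. Its extensions $\tau'$ to maximal parabolic subgroups satisfy $d_{\tau'}(\zeta)=0$. If $\tau$ becomes split after a $\sigma$-isomorphism, then $E$ is a closed point of $\cQ(\zeta)$.
\end{enumerate}
\end{proposition}

\subsection*{Finite generation}

\begin{theorem}\label{t:fg}
$R$ is a finitely generated normal domain. Hence $X$ is a normal projective variety with an action of $(T^\C)^n$.
\end{theorem}

\begin{proof}
The polytopes $\Pi(E)$ have finitely many vertices in all. For each vertex $\zeta$ choose finitely many homogeneous generators of $R(\zeta)$, and let $R'$ be the algebra generated by all of them.

Let $\zeta\in\Delta$ be any rational point, and suppose $\zeta\in\Pi(E)$. Write $\zeta$ as a rational convex combination of the vertices of $\Pi(E)$. At each of these vertices, one of the chosen generators of positive degree is nonzero at $E$. A suitable monomial in these generators lies in $R(\zeta)$ and is nonzero at $E$. By Proposition \ref{p:rational}(\ref{i:good}), the elements of positive degree in $R'\cap R(\zeta)$ therefore have no common zero on $\Proj R(\zeta)$. So $R(\zeta)$ is integral over $R'\cap R(\zeta)$. Every element of $R_{\ell,\lambda}$ with $\ell>0$ has a power in $R(\lambda/\ell)$. Hence $R$ is integral over $R'$.

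The ring $R$ embeds in the function field of an irreducible smooth chart of the total space of $L^{-1}$. So $R$ is a domain and its field of fractions is finitely generated. This field is then a finite extension of that of $R'$. By finiteness of integral closure, $R$ is a finite $R'$-module. Finally, a rational section of $L^\ell$ which is integral over $R$ has no poles, since $\cB$ is smooth. So $R$ is normal.
\end{proof}

\begin{corollary}\label{c:stable}
For every simple Lie algebra, the algebra of conformal blocks of every stable pointed curve is finitely generated.
\end{corollary}

\begin{proof}
For smooth pointed curves this is the theorem. The algebra of a smooth curve without marked points is the $T$-invariant part of the algebra with one marked point. For a singular curve, Manon \cite{Man} constructs a multiplicative filtration, finite at each level, with the following associated graded algebra. Take the tensor product of the algebras of the components of the normalization, with the preimages of the nodes marked, and pass to the invariants of a torus. This algebra is finitely generated by the theorem, and lifts of its generators generate the original algebra.
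\end{proof}

\subsection*{Affine charts}

For $x\in X$ let $\Pi(x)$ be the convex hull of the points $\lambda/\ell$ such that $R_{\ell,\lambda}$ does not vanish at $x$. This is a rational polytope which depends only on the orbit $O$ of $x$ under $(T^\C)^n$. We recall three standard facts about torus actions.
\begin{itemize}
\item $O/T^n\cong\R^{\dim\Pi(x)}$.
\item The polytopes of the orbits in $\bar O-O$ are proper faces of $\Pi(x)$.
\item For rational $\zeta$, the points of the GIT quotient $X\quot_\zeta(T^\C)^n=\Proj R(\zeta)$ correspond bijectively to the orbits with $\zeta\in\relint\Pi(x)$.
\end{itemize}

Let $R_\sigma$ be the sum of the $R_{\ell,\lambda}$ with $\lambda\in\ell\bar\sigma$. It is both a subring and a quotient ring of $R$, so $\Proj R_\sigma$ is closed in $X$. The set
\[
X_\sigma=\{\,x\in X\mid\relint\Pi(x)\subset\sigma\,\}
\]
is open in $\Proj R_\sigma$. It is covered by the affine charts $\{s\ne0\}$, where $s\in R(\zeta)$ is homogeneous of positive degree and $\zeta\in\sigma$ is rational. If $\Pi(E)$ meets $\sigma$, then evaluating $R_\sigma$ at $(E,e)$ gives a point $[E,e]_\sigma\in X_\sigma$. By Proposition \ref{p:rational}(\ref{i:sections}),
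\begin{equation}\label{e:polytope}
\Pi([E,e]_\sigma)=\Pi(E)\cap\bar\sigma.
\end{equation}

\begin{lemma}\label{l:chart}
The point $[E,e]_\sigma$ depends only on the image of $(E,e)$ in $\cF_\sigma$. Over each of the above charts, the resulting morphism has the form $[U'/\GL_d]\to U'\quot\GL_d$ with $U'$ smooth and affine. If $E$ is closed in $\cQ(\zeta)$ for some rational $\zeta\in\sigma$, then $(E,e)$ is the unique closed point of its fibre.
\end{lemma}

\begin{proof}
Let $\cB_s$, $\cF_s$ and $\cQ_s$ be the loci where $s\in R(\zeta)$ is nonzero. By Proposition \ref{p:rational}(\ref{i:good}), $\cQ_s$ is the quotient of a smooth affine variety by $\GL_d$. So is $\cF_s$, which is a torus torsor over it. We must show that the ring of functions on $\cF_s$ is the level zero part $R_\sigma[1/s]_0$.

The divisor of $s$ has finitely many components, because $\cB$ is of finite type away from codimension two. So the ring of functions on $\cB_s$ is $R[1/s]_0$. A function on $G'_\sigma/N_\sigma$ is constant if and only if it is invariant under the maximal torus of $G'_\sigma$. Hence the functions on $\cF_s$ are the functions on $\cB_s$ invariant under this torus. For $s'\in R_{\ell,\lambda}$, the level zero fraction $s'/s^k$ has weight $\lambda-\ell\zeta$. It is invariant exactly when this weight lies in $\fa_\sigma$. Since $\lambda\in\ell\Delta$, that means $\lambda\in\ell\bar\sigma$, as required.

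The part of $\cF_s$ lying over a closed point $E$ of $\cQ_s$ is the quotient of the torus $G_\sigma/G'_\sigma$ by $\operatorname{Aut}E$, acting by translations. All its points are closed. Each fibre of an affine quotient contains exactly one closed orbit, which gives the last assertion.
\end{proof}

\section{Two lemmas on flat connections}\label{s:lemmas}

\subsection*{Parallel reductions}

The first lemma lets us pass from a real weight to rational ones.

\begin{lemma}\label{l:interior}
Let $m\in Z$, $\xi=\Phi(m)\in\sigma$, $(E,e)=b(m)$ and $\Pi=\Pi(E)\cap\bar\sigma$. Then $\xi\in\relint\Pi$. For every rational $\zeta\in\relint\Pi$, the bundle $E$ is a closed point of $\cQ(\zeta)$.
\end{lemma}

\begin{proof}
Let $\tau$ be a reduction to a maximal parabolic subgroup and $v\ne0$ a meromorphic section of $\cL_\tau$. Away from the zeros and poles of $v$ and the $p_j$, the function $\log\|v\|$ is subharmonic. It is harmonic there only if $\cL_\tau$ is parallel. Near $p_j$ it equals $(\operatorname{ord}_{p_j}v+\inner{\mu_j,\xi_j})\log|z|+O(1)$. The distribution $d{*}d\log\|v\|$ has total mass zero, and its atoms contribute $2\pi d_\tau(\xi)$. Hence $d_\tau(\xi)\le0$, and equality forces $\tau$ to be parallel.

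Next let $\tau$ be a parallel reduction to any standard parabolic subgroup $P$. In the frame $u_j(1)$ it is a point of $G/P$ fixed by $\exp2\pi i\xi_j$. Every such point lies in the orbit of a $T$-fixed point $w_jP$ under the $j$th factor of $K'_\sigma$. After replacing $m$ by some $mk$ with $k\in K'_\sigma$, we may assume that the point is $w_jP$. Then the parallel reduction to $K\cap P$ defined by $\tau$ contains $u_jw_j$. Its complexification is a reduction to the Levi subgroup containing $e_jw_j$. So $\tau$ becomes split after a $\sigma$-isomorphism.

By \eqref{e:opposite}, it follows that any $d_\tau$ which vanishes at $\xi$ vanishes on all of $\Pi$. Since $\xi\in\sigma$, this shows that $\xi\in\relint\Pi$. In particular $\relint\Pi\subset\sigma$.

Now let $\zeta\in\relint\Pi$ be rational and take $\tau$ as in Proposition \ref{p:rational}(\ref{i:jh}). Each $d_{\tau'}$ is nonpositive on $\Pi$ and zero at $\zeta$. So it is zero on $\Pi$, and in particular at $\xi$. Hence each $\tau'$ is parallel, and therefore so is $\tau$. Thus $\tau$ becomes split, and $E$ is closed.
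\end{proof}

\subsection*{A monotonicity inequality}

\begin{lemma}\label{l:monotone}
Let $m=(A,u,\xi)$ and $m'=(A',u',\xi')$ be points of $Z$ with $\xi,\xi'\in\sigma$, and let $\psi\colon b(m)\to b(m')$ be a $\sigma$-isomorphism. Write the limit \eqref{e:limit}, taken in the frames $u|z|^\xi$ and $u'|z|^{\xi'}$, as
\[
\gamma^0=k\exp(\eta+\eta'),\qquad k\in K_\sigma,\quad\eta\in\fa_\sigma,\quad\eta'\in i\fk'_\sigma.
\]
\begin{enumerate}
\item\label{i:monotone} $\inner{\xi'-\xi,\eta}\le0$.
\item\label{i:equal} If $\xi'=\xi$, then $m=m'k$. Moreover, the strict $\sigma$-automorphisms of $b(m)$ form the complexification of the stabilizer of $m$ in $K'_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi=\psi_0e^{iy}$, where $\psi_0$ is an isomorphism of $K$-bundles and $y$ is a section of the adjoint $\fk$-bundle. Identify the two $K$-bundles by $\psi_0$, so that $\bar\partial_{A'}=e^{iy}\bar\partial_Ae^{-iy}$. Put $a=A'-A$, $A''=A+a/2$ and $\Lambda=\ad(iy)$. Then
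\[
a^{0,1}=-\frac{e^\Lambda-1}{\Lambda}\,\bar\partial_A(iy),\qquad
\bar\partial_{A''}(iy)=\frac{e^\Lambda+1}{2}\,\bar\partial_A(iy)=-\Psi a^{0,1},
\]
where $\Psi=\frac\Lambda2\coth\frac\Lambda2$. This is a real symmetric operator on $\fk$ with $\Psi\ge1$ and $\Psi y=y$. Taking real parts gives $d_{A''}y=\Psi{*}a$. Since $A$ and $A'$ are flat, $d_{A''}a=0$. For $h=\frac12|y|^2$ we get ${*}dh=-(y,a)$, and hence
\begin{equation}\label{e:bochner}
d{*}dh=(a\wedge{*}\Psi a)\ge(a\wedge{*}a).
\end{equation}

Put $\epsilon=\xi'-\xi$, and let $h_j(t)$ be the mean of $h$ over the circle $|z_j|=e^{-t}$. The holonomies of $A$ and $A'$ around this circle are at distance at most $\int|a_\theta|\,d\theta$ in $K$. As $K$ is simply connected, their conjugacy classes are at distance $2\pi|\epsilon_j|$. So \eqref{e:bochner} and the Cauchy--Schwarz inequality give
\[
h_j''(t)\ge\frac1{2\pi}\int|a_\theta|^2\,d\theta\ge|\epsilon_j|^2 .
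\]
Thus $h_j(t)-\frac12t^2|\epsilon_j|^2$ is convex. Integrating \eqref{e:bochner} over $\Sigma$ gives $\sum_jh_j'(0)\ge0$.

It remains to find the behaviour of $h_j$ as $t\to\infty$. In the unitary frames, $\psi$ is the matrix $|z|^{\xi'}\gamma|z|^{-\xi}$. Up to unitary factors on both sides this is $e^{-t\epsilon}\gamma^0$ multiplied on the right by a matrix tending uniformly to $1$. Since $\epsilon$ is central in $\fg_\sigma$, we have $e^{-t\epsilon}\gamma^0=k\exp(-t\epsilon+\eta+\eta')$. The triangle inequality in $G/K$ now gives $|y|=|{-t\epsilon_j}+\eta_j+\eta'_j|+o(1)$. As $\eta'_j$ is orthogonal to $\epsilon_j$,
\[
h_j(t)=\tfrac12t^2|\epsilon_j|^2-t\inner{\epsilon_j,\eta_j}+o(t).
\]
By convexity $h_j'(0)\le-\inner{\epsilon_j,\eta_j}$. Summing over $j$ proves (\ref{i:monotone}).

If $\epsilon=0$, then $h$ is bounded and subharmonic on $C^\circ$, hence constant. By \eqref{e:bochner} $a=0$, so $\psi_0$ and $y$ are parallel. The frames $ez^{-\xi}$ and $e'z^{-\xi}$ are parallel too, so $z^\xi\gamma z^{-\xi}$ is constant and equal to $\gamma^0$. At $z=1$ this says that $\psi_0(u(1))=u'(1)k$ and $iy=\eta+\eta'$. Hence $m=m'k$. If $m'=m$ and $\psi$ is strict, then $k$ lies in the stabilizer of $m$ in $K'_\sigma$, and $y(1)$ lies in its Lie algebra. Conversely, every such pair gives a strict automorphism.
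\end{proof}

\section{The master moduli space}\label{s:homeo}

\subsection*{The map}

Evaluating $R$ at $b(m)$ does not respect the identifications that define $M$. We correct this by damping the sections whose weights leave the face containing $\xi$. For $\xi\in\Delta$ and $\lambda\in\ell\Delta$ with $\ell>0$, put
\[
c_{\ell,\lambda}(\xi)=\prod_\beta\beta(\xi)^{\ell\beta(\lambda/\ell)/2},
\]
with the convention $0^0=1$. The exponents are nonnegative and additive in $(\ell,\lambda)$. So $c_{\ell,\lambda}(\xi)$ is continuous in $\xi$ and multiplicative in $(\ell,\lambda)$. For $m\in Z$ define $F(m)\in X$ by the graded homomorphism
\begin{equation}\label{e:map}
s\longmapsto c_{\ell,\lambda}(\Phi(m))\,s(b(m))\qquad(s\in R_{\ell,\lambda}).
\end{equation}

To interpret this, let $\xi=\Phi(m)\in\sigma$ and consider the function
\[
f=\tfrac12\sum_{\beta|_\sigma\ne0}(\beta\log\beta-\beta)
\]
on $\sigma$. Its Hessian is positive definite, and its gradient $\nabla f$ takes values in $\fa_\sigma$. The factor $c_{\ell,\lambda}(\xi)$ is zero unless $\lambda\in\ell\bar\sigma$. In that case it equals $e^{\inner{\lambda,\nabla f(\xi)}}$ times the $\ell$th power of a positive number depending only on $\xi$. Therefore, with $(E,e)=b(m)$,
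\begin{equation}\label{e:twist}
F(m)=[\hat b(m)]_\sigma,\qquad\text{where}\quad\hat b(m)=\bigl(E,e\exp\nabla f(\xi)\bigr).
\end{equation}

By Lemma \ref{l:interior} the polytope $\Pi(E)$ meets $\sigma$, so $F(m)$ is well defined. Formula \eqref{e:map} shows that $F$ is continuous and $T^n$-equivariant. By \eqref{e:twist} and Lemma \ref{l:chart} it descends to $M$. By \eqref{e:polytope} and Lemma \ref{l:interior},
\begin{equation}\label{e:relint}
\Phi(m)\in\relint\Pi(F(m)),
\end{equation}
and $\hat b(m)$ is the closed point of $\cF_\sigma$ over $F(m)$.

\subsection*{The main theorem}

\begin{theorem}\label{t:main}
Let $K$ be a simply connected compact Lie group, and let $g\ge0$ and $n\ge1$.
\begin{enumerate}
\item\label{i:homeo} $F\colon M\to X$ is a $T^n$-equivariant homeomorphism. It maps the piece of $M$ over a face $\sigma$ onto $X_\sigma$.
\item\label{i:orbit} For every $(T^\C)^n$-orbit $O$ in $X$, the map $\Phi\circ F^{-1}$ induces a homeomorphism from $O/T^n$ onto the relative interior of the polytope of $O$.
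\item\label{i:git} For every rational $\zeta\in\Delta$, $F$ induces a homeomorphism from the symplectic quotient $M\quot_\zeta T^n$ onto the GIT quotient $X\quot_\zeta(T^\C)^n$, which is the moduli space of semistable parahoric bundles of weight $\zeta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $F(m')=F(m)t$ with $t\in(T^\C)^n$. By \eqref{e:relint}, the points $\xi=\Phi(m)$ and $\xi'=\Phi(m')$ lie in the same face $\sigma$. The bundles $\hat b(m)t$ and $\hat b(m')$ are closed points of the same fibre. By Lemma \ref{l:chart} there is a strict $\sigma$-isomorphism $\psi$ between them, which we regard as a $\sigma$-isomorphism $b(m)\to b(m')$.

If $\xi=\xi'$, then $m\in m'K_\sigma$ by Lemma \ref{l:monotone}(\ref{i:equal}). Since $K_\sigma=K'_\sigma T^n$, the points $m$ and $m'$ lie in one $T^n$-orbit of $M$.

If $t=1$, then $\gamma^0\in\exp\bigl(\nabla f(\xi')-\nabla f(\xi)\bigr)G'_\sigma$. Lemma \ref{l:monotone}(\ref{i:monotone}) gives
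\[
\inner{\xi'-\xi,\nabla f(\xi')-\nabla f(\xi)}\le0 .
\]
Since $f$ is strictly convex, $\xi'=\xi$. Hence $\gamma^0\in G'_\sigma$, and $m\in m'K'_\sigma$ by Lemma \ref{l:monotone}(\ref{i:equal}). So $F$ is injective on $M$. As $M$ is compact, $F$ is a homeomorphism onto a closed subset of $X$.

Now fix an orbit $O$ with polytope $\Pi$, and put $M_O=F^{-1}(O)$. By \eqref{e:relint},
\[
M_O=F^{-1}(\bar O)\cap\Phi^{-1}(\relint\Pi).
\]
So $\Phi\colon M_O/T^n\to\relint\Pi$ is proper. We saw above that it is injective.

Let $\zeta\in\relint\Pi$ be rational. The orbit $O$ determines a point of $\Proj R(\zeta)$. By Proposition \ref{p:rational}(\ref{i:flat}) this point is the image of some $b(m)$ with $\Phi(m)=\zeta$, and hence also the image of $F(m)$. Both $O$ and the orbit of $F(m)$ have $\zeta$ in the relative interior of their polytopes, so they coincide. Thus $\Phi(M_O)$ contains the rational points of $\relint\Pi$. Being closed in $\relint\Pi$, it is all of $\relint\Pi$. It follows that $M_O/T^n$ is homeomorphic to $\relint\Pi$.

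The map $F$ embeds this manifold as a closed subset of $O/T^n\cong\R^{\dim\Pi}$. By invariance of domain the image is also open. Hence $F(M_O)=O$. This proves (\ref{i:homeo}) and (\ref{i:orbit}). By (\ref{i:orbit}), the map in (\ref{i:git}) is a continuous bijection between compact Hausdorff spaces.
\end{proof}

\begin{example}
Let $g=0$ and $n=2$. The space $R_{\ell,\lambda}$ is one-dimensional if $\lambda\in\ell\Delta$ and $\lambda_2$ is dual to $\lambda_1$, and is zero otherwise. So $R$ is a polynomial ring with one generator for each vertex of the alcove. The variety $X$ is then the weighted projective space that appears in \cite[\S5]{HJS1}.
\end{example}

\section{K\"ahler structures}\label{s:kahler}

\subsection*{The strata as subvarieties}

Fix a stratum $S$ of $M$ over a face $\sigma$, and a point $m=(A,u,\xi)\in Z$ representing a point of $S$. Let $H$ be the stabilizer of $m$ in $K'_\sigma$. Let $\cE$ be the sheaf of infinitesimal strict $\sigma$-automorphisms of $\hat b(m)$. It agrees with $\ad E$ over $C^\circ$. In the frame $e_j$ it is spanned by the root vectors $z^kx_\alpha$ with $k+\alpha(\xi_j)\ge0$, by $z\ft^\C$, and by the part of $\ft^\C$ lying in the $j$th factor of $\fg'_\sigma$. The tangent space of $\cF_\sigma$ at $\hat b(m)$ is $H^1(C,\cE)$. By Lemma \ref{l:monotone}(\ref{i:equal}) the automorphism group of this point is $H^\C$.

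\begin{lemma}\label{l:luna}
$F(S)$ is a smooth locally closed subvariety of $X$, and its tangent space at $F(m)$ is $H^1(C,\cE)^H$.
\end{lemma}

\begin{proof}
Apply Luna's slice theorem \cite{Lun} to the charts of Lemma \ref{l:chart}. It partitions each chart into finitely many smooth locally closed subvarieties, according to the conjugacy class of the stabilizer of the closed orbit. The tangent space to such a piece is the fixed part of the normal space to the orbit.

On both the symplectic and the algebraic side, nearby stabilizers are conjugate to subgroups of the given one. A compact or reductive group is not isomorphic to a proper closed subgroup of itself. So on both sides the connected pieces are the components of the sets on which the isomorphism class of the stabilizer is constant. The stabilizers are $H$ and $H^\C$ respectively, so the homeomorphism $F$ matches these components.
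\end{proof}

\subsection*{The derivative}

Let $\cW$ be the symplectic normal space at $m$ to the $K'_\sigma$-orbit in the cross-section of $M(\Sigma)$ over $\sigma$. Its elements are represented by $d_A$-closed $\fk$-valued one-forms $a$ on $C^\circ$ such that
\[
a=\nu_j\,d\theta\quad\text{on }D_j,\qquad\nu\in i\fa_\sigma .
\]
They are taken modulo forms $d_Av$, where $v$ is parallel on the discs and $v(1)\in\fk'_\sigma$. By \cite{SL}, the tangent space to $S$ is $\cW^H$.

Let $Q$ be the Hessian of $f$ at $\xi$, viewed as a positive operator on $i\fa_\sigma$. Let $\chi$ be a cutoff function equal to $1$ on the discs and supported in slightly larger ones. A variation $a$ changes $\xi$ by $-i\nu$. It changes the frame $u|z|^\xi\exp\nabla f(\xi)$ of $\hat b(m)$ by $w=-i(\nu\log|z|+Q\nu)$. So the derivative of $\hat b$ is given by the $H$-equivariant map
\[
\kappa\colon\cW\to H^1(C,\cE),\qquad\kappa(a)=[a^{0,1}+\bar\partial_A(\chi w)].
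\]
The form in brackets vanishes on the discs.

\begin{lemma}\label{l:derivative}
$\kappa$ is an isomorphism of real vector spaces. The complex structure $J$ which it induces on $\cW$ preserves $\omega$, and $\omega(a,Ja)>0$ for $a\ne0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the Serre dual of $H^1(C,\cE)$. By the local description of $\cE$, it consists of the holomorphic $\ad E$-valued one-forms $\phi$ on $C^\circ$ which on the discs have the form
\[
\phi=r_\phi\,dz/z+d_Av_\phi .
\]
Here $r_\phi=r'_\phi+ir''_\phi$ with $r'_\phi,r''_\phi\in i\fa_\sigma$, and $v_\phi$ is holomorphic with $|v_\phi|=O(|z|^c)$ for some $c>0$. By Stokes's theorem the duality pairing is
\[
\{\kappa(a),\phi\}=\int_\Sigma(a\wedge\phi)-2\pi(Q\nu,r_\phi).
\]
Take real parts with respect to $\fk$, and put
\[
a_\phi=\re\phi-d_A\bigl(\chi\,(r'_\phi\log|z|+\re v_\phi+Qr'_\phi)\bigr).
\]
This form equals $-r''_\phi\,d\theta$ on the discs, so it defines an element of $\cW$. The $\ft^\C$-component of $v_\phi$ has mean zero on $|z|=1$. Using this, two more applications of Stokes's theorem give
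\begin{align}
\omega(a,a_\phi)&=\re\{\kappa(a),\phi\},\label{e:dual}\\
\omega(a_\rho,a_\phi)&=\int_\Sigma(\re\rho\wedge\re\phi)
+\sum_j\int_{D_j}(\re d_Av_\rho\wedge\re d_Av_\phi)\label{e:hermitian}\\
&\qquad+2\pi\bigl((Qr''_\rho,r'_\phi)-(Qr'_\rho,r''_\phi)\bigr)\notag
\end{align}
for $\rho,\phi\in\Omega$. We have $\re(-i\phi)={*}\re\phi$. So \eqref{e:hermitian} is unchanged when $\rho$ and $\phi$ are both multiplied by $-i$, and it is positive when $\phi=-i\rho\ne0$. In particular $\phi\mapsto a_\phi$ is injective.

We now count dimensions. The cross-section has codimension $n\dim K-\dim K_\sigma$ in $M(\Sigma)$, and $\cW$ has dimension $2\dim(K'_\sigma/H)$ less than the cross-section. Hence
\[
\dim\cW=(2g-2+n)\dim K+\dim K_\sigma-2\dim K'_\sigma+2\dim H .
\]
On the other hand $h^0(\cE)=\dim H$ and
\[
-\deg\cE=\tfrac12(n\dim K-\dim K_\sigma)+\dim K_\sigma-\dim K'_\sigma .
\]
By Riemann--Roch, $2h^1(\cE)=\dim\cW$. So $\phi\mapsto a_\phi$ is bijective. By \eqref{e:dual} and the nondegeneracy of $\omega$, so is $\kappa$.

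Define $Ja_\phi=a_{-i\phi}$. By \eqref{e:hermitian}, $J$ preserves $\omega$ and $\omega(a,Ja)>0$ for $a\ne0$. Finally, \eqref{e:dual} gives
\[
\re\{\kappa(Ja),\phi\}=-\omega(a,Ja_\phi)=\omega(a,a_{i\phi})=\re\{i\kappa(a),\phi\}
\]
for all $\phi$. Hence $\kappa J=i\kappa$.
\end{proof}

The restriction of $F$ to $S$ is smooth by \eqref{e:twist}. Its derivative is the restriction of $\kappa$ to $H$-invariants. Lemmas \ref{l:luna} and \ref{l:derivative} therefore give our last result.

\begin{theorem}\label{t:kahler}
The homeomorphism $F$ maps every stratum of the master moduli space diffeomorphically onto a smooth locally closed subvariety of $X$. The symplectic form of the stratum is a K\"ahler form on this subvariety.
\end{theorem}

\appendix

\section{Equivariant bundles}\label{s:appendix}

Here we deduce Proposition \ref{p:rational} from the theory of bundles on a covering curve. The method is that of \cite{Tel,TW,BS}, and the treatment of sections follows Faltings \cite{Fal}.

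\subsection*{The covering curve}

Choose $k\ge2$ such that each $k\zeta_j$ is in the coroot lattice. By Selberg's lemma there is a Galois cover $\pi\colon Y\to C$, with group $\Gamma$ and $Y$ of genus at least two, which has ramification index $k$ over each $p_j$. We allow further branch points, so that $Y$ exists for all $g$ and $n$. Near a point above $p_j$ choose a coordinate with $\tilde z^k=z_j$.

For a framed bundle $(E,e)$, let $\tilde E$ be the $\Gamma$-equivariant modification of $\pi^*E$ in which $e_j\tilde z^{-k\zeta_j}$ is a frame. This identifies $\cQ_\sigma$ with the stack of equivariant $G$-bundles on $Y$ of the corresponding local type, which is trivial at the further branch points. This is proved in \cite[\S5]{BS}, by an argument local on $C$.

Reductions $\tau$ of $E$ correspond to invariant reductions of $\tilde E$. For a maximal parabolic subgroup, the line bundle of the latter has degree $|\Gamma|\,d_\tau(\zeta)$. The canonical reduction of an unstable bundle is invariant. So $\zeta\in\Pi(E)$ if and only if $\tilde E$ is semistable. Fix a faithful representation $V$ of $G$. By \cite{RR}, $\tilde E$ is semistable if and only if $\tilde E(V)$ is.

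\subsection*{The quotient}

The morphism $E\mapsto\tilde E(V)$ from $\cQ_\sigma$ to the stack of $\mathrm{SL}(V)$-bundles on $Y$ is affine and of finite type. Indeed, reductions to $G$ and equivariant structures are sections of affine schemes over the projective curve $Y$, and fixing the local type is an open and closed condition. From the GIT construction of the moduli space $\mathbf M_V$ of semistable $\mathrm{SL}(V)$-bundles we obtain a presentation $\cQ(\zeta)=[U/\GL_d]$, together with a good quotient $U\to\mathbf M$ such that $\mathbf M$ is affine over $\mathbf M_V$.

Let $\tilde E$ be semistable. Choose an invariant metric on $Y$ and an invariant reduction of $\tilde E$ to $K$. The Yang--Mills flow of the Chern connection commutes with $\Gamma$ and stays in the orbit of the invariant complex gauge group. It converges to a flat connection \cite{Das,Rad}; compare \cite[\S3]{TW}. So the closure of every point of $\cQ(\zeta)$ contains an equivariant flat $K$-bundle. Since the frame $e_jz_j^{-\zeta_j}$ of $b(m)$ is parallel, these flat bundles are exactly the ones obtained from the $b(m)$ with $\Phi(m)=\zeta$. This proves (\ref{i:flat}). It also shows that $\mathbf M$ is a continuous image of a compact space. Hence $\mathbf M$ is complete, and therefore finite over $\mathbf M_V$.

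By the Hilbert--Mumford theorem, every point of $\cQ(\zeta)$ degenerates to a closed point along a one-parameter subgroup. Such a degeneration is the passage from $\tilde E$ to the Levi quotient of an invariant parabolic reduction $\tau$ \cite[\S1]{Hei}. The limit is semistable, so all characters have degree zero on $\tau$. If $\tau$ is split, its Levi reduction extends to $\tilde E$, and then $\tilde E$ is isomorphic to the limit. This proves (\ref{i:jh}).

\subsection*{Sections}

Let $\Theta$ be the inverse of the determinant of cohomology of $\tilde E(V)$. It descends to an ample line bundle on $\mathbf M_V$ \cite{DN}, and hence on $\mathbf M$. A section of a positive power of $\Theta$ on $\cQ_\sigma$ vanishes at every unstable point, by the Hilbert--Mumford criterion applied to the canonical reduction \cite[\S1]{Hei}.

Generalized theta functions are sections of powers of $\Theta$ on the whole stack, and they have no common zero on the semistable locus \cite{Fal}. So $\bigoplus_lH^0(\mathbf M,\Theta^l)$ is integral over the algebra they generate. Since $\cQ_\sigma$ is smooth and irreducible, these sections extend to $\cQ_\sigma$. The section ring of $\Theta$ on $\cQ_\sigma$ is thus finitely generated, and its $\Proj$ is $\mathbf M$.

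It remains to identify this ring with $R(\zeta)$. Let $d_V$ be the Dynkin index of $V$, so that $\sum_\mu\inner{\mu,\xi}\mu=d_V\xi$, the sum running over the weights of $V$ with multiplicity. Put $\ell_0=d_V|\Gamma|$. The inverse determinant of cohomology of $E(V)$ is $L^{d_V}$ \cite{LS}. As $\det E(V)$ is trivial, that of $\pi^*E(V)$ is $L^{\ell_0}$.

At each of the $|\Gamma|/k$ points above $p_j$, the bundle $\tilde E(V)$ differs from $\pi^*E(V)$ by multiplying the weight space $V_\mu$ by $\tilde z^{-k\inner{\mu,\zeta_j}}$. The relative determinant is the line associated with the character $kd_V\zeta_j$ of $B$. So the pullback of $\Theta$ to $\cB/(T^\C)^n$ is $L^{\ell_0}$ twisted by the character $-\ell_0\zeta$. The sections of its $l$th power form $R_{l\ell_0,l\ell_0\zeta}$. The morphism $\cB/(T^\C)^n\to\cQ_\sigma$ is a bundle of flag manifolds, so pullback is an isomorphism on sections. This proves (\ref{i:sections}) and (\ref{i:good}).

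\section*{Notation Index}

\begin{tabular}{lll}
$\Delta$, $\sigma$, $\fa_\sigma$ & product of alcoves, face, direction of the face & \S\ref{s:flat}\\
$K_\sigma$, $K'_\sigma$ & centralizer of a face, its commutator subgroup & \S\ref{s:flat}\\
$Z$, $M$, $\Phi$ & flat connections, master moduli space, moment map & \S\ref{s:flat}\\
$\cB$, $\cF_\sigma$, $\cQ_\sigma$ & stacks of framed and parahoric bundles & \S\ref{s:flat}\\
$R$, $X$ & algebra of conformal blocks, its $\Proj$ & \S\ref{s:flat}\\
$b(m)$ & framed bundle of a flat connection & \S\ref{s:flat}\\
$\Pi(E)$, $\Pi(x)$ & stability polytope, weight polytope & \S\ref{s:algebra}\\
$f$, $\hat b(m)$, $F$ & potential, rescaled bundle, the homeomorphism & \S\ref{s:homeo}
\end{tabular}

\end{document}
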